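# Limits of definable families in homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a linear Lie group $G$. We classify the limit distributions in $G/\Gamma$ of all sequences of maps into $G$ that are uniformly definable in a polynomially bounded o-minimal structure. No non-contraction, stability or non-degeneracy hypothesis is needed. As an application we answer, for lattices, Shah's question on polynomial trajectories over arbitrary boxes. For nilmanifolds and arbitrary o-minimal structures we also determine exactly which sets are Hausdorff limits of definable families, answering a question of Peterzil and Starchenko.

## 1. Introduction

Fix an o-minimal expansion of the real field. A sequence of sets or maps is *uniformly definable* if its members belong to one definable family. Let $G\subset \mathrm{SL}_q(\mathbb R)$ be a closed connected subgroup, $\Gamma\subset G$ a lattice, and $\pi:G\to X=G/\Gamma$ the projection. We ask what the images in $X$ of a uniformly definable sequence can converge to, as measures and as sets.

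### Previous results

*Sets.* For unipotent $G$, Peterzil and Starchenko described the closure of the image of a single definable set [PS1]. In [PS2] they asked for the possible Hausdorff limits of a definable family, and how these vary with $\Gamma$. For one-parameter families they decided when the limit is the whole space for all finite-index subgroups of $\Gamma$. They identified all limits only for polynomial dilations without constant term in tori.

*Measures.* Ratner's theorem [R] and the linearization method [DM] have been applied to several classes of sequences:

- polynomial trajectories (Shah [S2]);
- translates of orbits (Eskin–Mozes–Shah [EMS]), and of pieces of reductive orbits under a stability hypothesis (Richard–Zamojski [RZ]);
- diagonal translates of analytic curves (Shah [S3], Yang [Y]).

Kra, Shah and Sun [KSS] treated dilated curves in nilmanifolds. The most general o-minimal result we know is due to Bersudsky, Shah and Xing [BSX]. It gives equidistribution for a single *non-contracting* curve definable in a polynomially bounded structure.

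### New results

For a closed subgroup $H$, let $H_u$ be the subgroup generated by its unipotent one-parameter subgroups. Let $\mathcal H$ be the set of closed connected $H\subset G$ such that $H\cap\Gamma$ is a lattice in $H$ and $H_u$ is ergodic for the $H$-invariant probability measure $m_H$ on $\pi(H)$. The trivial group belongs to $\mathcal H$.

**Theorem A.** *Suppose that the structure is polynomially bounded, or that $G$ is unipotent. Let $\Omega\subset\mathbb R^d$ be open and definable, and let $\phi_n:\Omega\to G$ be uniformly definable. After passing to a subsequence, there are finitely many disjoint definable open sets $U$, covering $\Omega$ up to a set of dimension $<d$, on each of which one of the following holds.*

*(i) $\pi(\phi_n(s))\to\infty$ locally uniformly on $U$.*

*(ii) There are $H\in\mathcal H$, a continuous definable map $\psi:U\to G$, and factorizations*
$$\phi_n(s)=\beta_n(s)\,h_n(s)\,\gamma_n,\qquad h_n(s)\in H_u,\quad \gamma_n\in\Gamma,$$
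*with $\beta_n\to\psi$ locally uniformly, such that for all bounded measurable $B\subset U$ and $f\in C_c(X)$,*
$$\int_B f(\phi_n(s)\Gamma)\,ds\longrightarrow\int_B\int f(\psi(s)x)\,dm_H(x)\,ds .$$

The theorem applies to every sequence of semialgebraic maps of bounded complexity. It applies to $g_nf(s)g_n'$ for any $f$ analytic near a closed cube and arbitrary $g_n,g_n'\in G$. It also applies to $\phi(T_ns)g_n$ for any definable curve $\phi$, contracting or not. Identifying $H$ in a given example is a separate algebraic problem, which the papers above solve in their settings.

Polynomial boundedness is necessary for general $G$. Without it $\exp$ is definable [Mi], and the maps $s\mapsto\mathrm{diag}(e^{ns},e^{-ns})g$ produce every ergodic probability measure of the geodesic flow, including the fractal ones.

**Corollary 1.** *Let $\Theta:\mathbb R^d\to G$ be a polynomial map with $\Theta(0)=e$, and let $x\in X$. Then $\overline{\Theta(\mathbb R^d)x}$ is the support of a homogeneous probability measure $m$. For any convex bodies $B_n\ni0$ whose inradii tend to infinity,*
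$$\frac1{|B_n|}\int_{B_n}f(\Theta(t)x)\,dt\longrightarrow\int f\,dm\qquad(f\in C_c(X)).$$

Shah [S2] proved this for balls, and for boxes when $\Theta$ is a product of one-variable maps. He asked whether the product assumption can be removed. Zhang [Z] gave a partial answer.

**Corollary 2 (a Weyl criterion).** *Let $X=\mathrm{SL}_q(\mathbb R)/\mathrm{SL}_q(\mathbb Z)$ with $q\ge2$, and let $\phi_n$ be as in Theorem A. Let $D$ be the set of integer vectors of $\bigwedge\mathfrak{sl}_q$ not fixed by $G$. Then $\pi\circ\phi_n$ equidistributes to Haar measure on every ball $B\subset\Omega$ if and only if, for every such ball,*
$$\inf_{v\in D}\ \sup_{s\in B}|\phi_n(s)v|\to\infty .$$

No comparable classification of limit *sets* is possible for general $G$, since the closure of a single geodesic can be fractal. For nilmanifolds there is one. A closed connected subgroup $L$ of a unipotent group is *rational* if $L\cap\Gamma$ is a lattice in $L$.

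**Theorem B.** *Let $G$ be unipotent, let the o-minimal structure be arbitrary, and let $d\geq1$. A nonempty closed set $Y\subset X$ is the Hausdorff limit of $\pi(F_n)$, for some uniformly definable sets $F_n\subset G$ of dimension at most $d$, if and only if*
$$Y=\pi(Z_1L_1)\cup\dots\cup\pi(Z_rL_r)$$
*with $Z_i\subset G$ definable of dimension at most $d$ and $L_i$ rational.*

For tori we also describe the set of all limits of a given family, uniformly in $\Gamma$. Write $L^\Gamma$ for the smallest $\Gamma$-rational subspace containing $L$.

**Theorem C.** *Let $(F_t)_{t>0}$ be a family of nonempty subsets of $\mathbb R^m$, definable in any o-minimal structure. There are definable sets $Z_1,\dots,Z_r\subset\mathbb R^m$, subspaces $L_1,\dots,L_r\subset\mathbb R^m$ and a subspace $V\subset(\mathbb R^m)^r$ such that, for every lattice $\Gamma$, the Hausdorff limits of $\pi(F_t)$ at $\infty$ are exactly the sets*
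$$\bigcup_{i=1}^r\pi(v_i+Z_i+L_i^\Gamma),\qquad (v_1,\dots,v_r)\in V^{\Gamma^r}.$$

We do not claim such uniformity in $\Gamma$ for non-abelian $G$.

The nonstandard viewpoint is that of [PS1, PS2]. Obtaining unipotent invariance from a derivative follows [S2, S3]. Linearization and passage to a normalizer follow [DM, MS, EMS], and the factorization is analogous to that of Green and Tao [GT]. The main new tools are a Remez inequality uniform in definable families (Section 3) and two inductions (Sections 5 and 7). These work because definable data remain definable on passing to subgroups and quotients.

## 2. Definable maps over an ultrapower

Fix a nonprincipal ultrafilter on $\mathbb N$ and write ${}^*S$ for the ultrapower of $S$. We use transfer and overspill freely. Let $\mathcal O\subset{}^*\mathbb R$ be the ring of finite numbers, $\operatorname{st}$ the standard part, and $\approx$ infinitesimal closeness. Let $G(\mathcal O)$ be the group of elements of ${}^*G$ with finite entries.

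A uniformly definable sequence determines a set definable, with parameters, in the o-minimal structure ${}^*\mathbb R$. We call such sets *∗-definable*. Sets definable in the pair $({}^*\mathbb R,\mathcal O)$ are *$\mathcal O$-definable*. We use the following results of [DL] and [D, §§1–2].

- **(O1)** If $\mathcal X$ is $\mathcal O$-definable, the set $\operatorname{st}\mathcal X$ of standard parts of its finite points is definable. If $\mathcal X$ is ∗-definable, then $\dim\operatorname{st}\mathcal X\le\dim\mathcal X$.
- **(O2)** An $\mathcal O$-definable subset of ${}^*\mathbb R$ is a finite union of convex sets.
- **(O3)** For an $\mathcal O$-definable family $(\mathcal X_t)$ there are finitely many ∗-definable maps $f_j$ such that each nonempty $\mathcal X_t$ contains some $f_j(t)$.
- **(O4)** If an elementary substructure $\mathcal K$ of the o-minimal structure ${}^*\mathbb R$ contains an infinite number, then $(\mathcal K,\mathcal K\cap\mathcal O)\prec({}^*\mathbb R,\mathcal O)$.

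To *subdivide* an open definable $\Omega\subset\mathbb R^d$ is to remove a closed definable set of dimension $<d$ and treat each remaining connected component $U$, called a *piece*, separately. A property holds *over $U$* if it holds at every point of $\operatorname{st}^{-1}U$. A *real* ball has real centre and real positive radius.

**Lemma 2.1.** *Let $f$ be a ∗-definable function on ${}^*\Omega$, let $w$ be a definable map from $\Omega$ to a real vector space, and let $r\ge1$. After subdivision, the following hold on each piece $U$.*

*(a) Over $U$, $f$ is $C^r$ and has constant sign, possibly zero. Either $f$ is infinite over $U$, or $f\approx\bar f$ over $U$ for a continuous definable $\bar f:U\to\mathbb R$.*

*(b) If $f$ is finite, or infinitesimal, over $U$, then so are its first partial derivatives.*

*(c) The map $w$ is continuous, and $w(O)$ has the same linear span for all nonempty open $O\subset U$.*

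*Proof.* (a) Outside a ∗-definable set of dimension $<d$, $f$ is $C^r$ with locally constant sign. Remove the standard part of that set, using (O1).

The standard part of the graph of $f/(1+|f|)$ is definable of dimension at most $d$. After subdivision its fibres over $U$ are therefore finite. They are intervals by the intermediate value theorem, so they are points. Subdivide so that the resulting definable function is continuous, and either equals $\pm1$ or avoids $\pm1$.

(b) Apply (a) to $\partial_if$, and use the mean value theorem on a short real segment.

(c) Let $V_s$ be the span of the image under $w$ of a sufficiently small ball about $s$. It depends definably on $s$, and $V_{s'}\subset V_s$ for $s'$ near $s$. So $V_s$ is constant on any connected open set where its dimension is constant. ∎

**Lemma 2.2.** *Let $\phi:{}^*\Omega\to\mathrm{GL}_q({}^*\mathbb R)$ be ∗-definable, and let $1\le i\le d$. After subdivision, on each piece $U$ one of the following holds.*

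*(a) The matrix $\xi=\partial_i\phi\cdot\phi^{-1}$ is finite over $U$.*

*(b) There are a ∗-definable $\eta>0$, with $\eta\approx0$ and $\nabla\eta\approx0$ over $U$, and a continuous definable $w:U\to\mathfrak{gl}_q(\mathbb R)$ with $|w|=1$, such that over $U$*
$$\phi(s+t\eta(s)e_i)\,\phi(s)^{-1}\approx e^{tw(s)}\qquad(t\in\mathcal O).\tag{1}$$

*If the structure is polynomially bounded, every $w(s)$ in (b) is nilpotent.*

*Proof.* By Lemma 2.1 we may suppose that $|\xi|$ is infinite over $U$. Put $\eta=1/|\xi|$. After subdivision, $\nabla\eta\approx0$ and $\eta\xi\approx w$ for a continuous definable $w$.

Put $s_t=s+t\eta(s)e_i$. For finite $t$, the mean value theorem gives $\eta(s_t)/\eta(s)\approx1$. The left side $y(t)$ of (1) satisfies $y(0)=1$ and $y'=\eta(s)\xi(s_t)y$, where $\eta(s)\xi(s_t)\approx w(s)$. Gronwall's inequality gives (1).

Fix $s\in U$. By (1) and (O1), the map $t\mapsto e^{tw(s)}$ is definable on all of $\mathbb R$. Hence so is $t\mapsto e^{t\lambda}$ for every eigenvalue $\lambda$ of $w(s)$. O-minimality forces $\operatorname{Im}\lambda=0$, and polynomial boundedness forces $\operatorname{Re}\lambda=0$. ∎

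If $\phi$ takes values in ${}^*G$ for a closed subgroup $G$, then $w$ takes values in its Lie algebra $\mathfrak g$. If (a) holds for every $i$, then $\phi(s)\phi(s')^{-1}$ is finite for all $s,s'$ over $U$, by Gronwall's inequality.

Let $\Lambda\subset G$ be a closed subgroup. The *limit measure* of $\phi:{}^*\Omega\to{}^*G$ on $\Omega\times G/\Lambda$ is
$$\mu(F)=\operatorname{st}\int F(s,\phi(s)\Lambda)\,ds\qquad(F\in C_c(\Omega\times G/\Lambda)).$$
It disintegrates as $\mu=\int\delta_s\otimes\mu_s\,ds$, with each $\mu_s$ of mass at most $1$. Unless stated otherwise, $\Lambda=\Gamma$. We call $\phi$ *tight* if almost every $\mu_s$ has mass $1$.

**Lemma 2.3.** *Let $\eta$ be as in Lemma 2.2(b), and let $w:U\to\mathfrak g$ be continuous. Suppose that for all $s$ over $U$ and all real $t$ we have $\phi(s+t\eta(s)e_i)\Lambda=g\phi(s)\Lambda$ for some $g\approx e^{tw(s)}$. Then almost every $\mu_s$ is invariant under $e^{\mathbb Rw(s)}$.*

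*Proof.* On each compact real ball in $U$, the map $s\mapsto s+t\eta(s)e_i$ is infinitely $C^1$-close to the identity. Changing variables shows that $\mu$ is invariant under $(s,x)\mapsto(s,e^{tw(s)}x)$. Use this for rational $t$, then continuity. ∎

## 3. A uniform Remez inequality

In Sections 3–6 the structure is polynomially bounded. Part (a) below is the $(C,\alpha)$-good property of [KM]. A version for a single non-contracting curve was proved in [BSX].

**Proposition 3.1.** *Let $\mathcal V$ be the ${}^*\mathbb R$-span of ∗-definable functions $f_1,\dots,f_m$ on ${}^*\Omega$, and put $\alpha=1/(dm)$. After subdivision, the following hold on each piece $U$.*

*(a) For each compact $K\subset U$ there is a real $C$ such that*
$$\bigl|\{s\in B:|f(s)|<\varepsilon\sup\nolimits_B|f|\}\bigr|\le C\varepsilon^\alpha|B|\tag{2}$$
*for all $f\in\mathcal V$, all $\varepsilon>0$, and all balls $B$ of radius at most $1/C$ centred in ${}^*K$.*

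*(b) If $f\in\mathcal V$ is finite, or infinitesimal, over some real ball in $U$, then it is so over $U$.*

*Proof.* A nonzero $1\times1$ matrix is not nilpotent. So by Lemmas 2.1 and 2.2, after subdivision, any given ∗-definable function $g$ either vanishes over $U$ or has $\partial_ig/g$ finite over $U$.

Fix $i$ and define differential operators
$$P_0=1,\qquad P_j=(\partial_i-b_j)P_{j-1},\qquad b_j=\frac{\partial_i(P_{j-1}f_j)}{P_{j-1}f_j},$$
with $b_j=0$ on pieces where the denominator vanishes. Then $P_j$ kills $f_1,\dots,f_j$. So $P_m=\partial_i^m+\cdots$ kills $\mathcal V$. After subdivision, its coefficients and as many of their derivatives as we need are finite over $U$.

Let $k=dm$, and let $Jf$ be the vector of all derivatives of $f$ of order at most $k$. Every multi-index of length $k+1$ has an entry $\ge m$. Differentiating the corresponding equation $P_mf=0$ gives
$$|D^{k+1}f|\le A\,|Jf|\qquad(f\in\mathcal V),$$
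where $A$ is an internal function that is finite over $U$. By Gronwall's inequality, each $f\in\mathcal V$ either vanishes over $U$ or is a scalar multiple of a *normalized* function. By this we mean one for which $Jf$ and $D^{k+1}f$ are finite over $U$ and $Jf$ is nowhere infinitesimal.

The standard part of a normalized function is $C^k$ with nowhere vanishing $k$-jet. It therefore vanishes identically on no ball. This proves (b).

For (a), let $f$ be normalized, and let $B=B(s,r)$ with $s\in{}^*K$ and $r\approx0$. Consider $g(y)=f(s+ry)$ on the unit ball. Its Taylor polynomial of degree $k$ has a coefficient of size at least $cr^k$, with $c>0$ real. The remainder has $C^k$-norm $O(r^{k+1})$. So $g/\sup|g|$ is infinitely $C^k$-close to a nonzero real polynomial, of some degree $l\le k$.

If $l=0$, then (2) holds with constant $2$. Otherwise some directional derivative of order $l$ of $g/\sup|g|$ is bounded below in absolute value by a positive real. Recall that if $|u^{(l)}|\ge c$ on an interval, then $|\{|u|<\varepsilon\}|\le C_l(\varepsilon/c)^{1/l}$. Applying this on parallel lines gives (2) with a finite constant.

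Thus the internal assertion in (a) holds for every infinite $C$. By overspill it holds for a real $C$. ∎

Both statements extend to vector-valued functions with coordinates in $\mathcal V$. We combine (a) with the following consequence of Vitali's covering lemma.

**(V)** If each point of a measurable set $E$ is the centre of a ball $B\subset O$ with $|E\cap B|\le\theta|B|$, where $O$ is bounded, then $|E|\le5^d\theta|O|$.

## 4. Escape of mass

We recall some reduction theory. The space $X$ maps properly and equivariantly onto a product of spaces $S/\Lambda$, where $S$ is an adjoint semisimple quotient of $G$ without compact factors and $\Lambda$ is an irreducible lattice (see [BQ, §6]). By the arithmeticity theorem [Ma] and by [GR], each noncompact factor is of one of two kinds.

- *Arithmetic.* The group $\Lambda$ preserves a lattice $\mathfrak s_{\mathbb Z}\subset\mathfrak s$, and $g\Lambda\to\infty$ exactly when the shortest nonzero vector of $g\mathfrak s_{\mathbb Z}$ tends to $0$. Put $D=\bigwedge\mathfrak s_{\mathbb Z}\setminus\{0\}$.
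- *Rank one.* The cusps give a closed discrete $\Lambda$-invariant set $D\subset\bigwedge\mathfrak s$ of nonzero vectors, such that $g\Lambda\to\infty$ exactly when $\min_{v\in D}|gv|\to0$. Each $gD$ contains, up to sign, at most one vector of norm at most $1$.

The matrix entries of these representations of $G$ are polynomials.

**Proposition 4.1.** *Let $\phi:{}^*\Omega\to{}^*G$ be ∗-definable. After subdivision, on each piece $U$, either $\phi$ is tight, or $\phi v\approx0$ over $U$ for one of the sets $D$ and some $v\in{}^*D$. In the second case $\phi(s)\notin G(\mathcal O)\,{}^*\Gamma$ for all $s$ over $U$.*

*Proof.* The last assertion holds because $D$ is $\Gamma$-invariant and bounded away from $0$.

Apply Proposition 3.1 to the matrix entries of $\phi$ in these representations, and suppose the second alternative fails on $U$. Let $B_0\subset U$ be a sufficiently small real ball. By Proposition 3.1(b) and overspill there is a real $\kappa>0$, which we take small, with $\sup_{{}^*B_0}|\phi v|>\kappa$ for all $v\in{}^*D$.

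For an arithmetic factor, this bound and (2) are the two hypotheses of [KM, Theorem 5.2]. That theorem says that $\phi(s)\,{}^*\mathfrak s_{\mathbb Z}$ has a nonzero vector shorter than $\varepsilon$ only on a proportion $O((\varepsilon/\kappa)^\alpha)$ of ${}^*B_0$.

For a rank one factor and $\varepsilon<\kappa$, let $E$ be the set of $s\in{}^*B_0$ with $|\phi(s)v|<\varepsilon$ for some $v\in{}^*D$. Given such $s$ and $v$, choose a ball $B\subset{}^*(3B_0)$ centred at $s$ with $\sup_B|\phi v|=\kappa$. By uniqueness of short vectors, $|\phi v|<\varepsilon$ on $E\cap B$. Now (2) and (V) give $|E|=O((\varepsilon/\kappa)^\alpha)|B_0|$.

The implied constants are real, so letting $\varepsilon\to0$ proves tightness. ∎

## 5. Proof of Theorem A for polynomially bounded structures

Until the last paragraph of this section, $G\subset\mathrm{SL}_q(\mathbb R)$ is connected and semialgebraic, and $\Gamma$ is *any* discrete subgroup of $G$. Define $\mathcal H$ as before. For $L\in\mathcal H$ fix a nonzero $p_L\in\bigwedge^{\dim L}\mathfrak l$. We use two known facts.

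**(R)** ([R]; [DM, Theorem 3.4]; see [MS, §§2–3].) The set $\mathcal H$ is countable. For $L\in\mathcal H$, the set $L\Gamma$ is closed, and $\Gamma p_L$ is closed and discrete in $\bigwedge\mathfrak g$. If $W$ is generated by unipotent one-parameter subgroups, every ergodic $W$-invariant probability measure on $G/\Gamma$ has the form $gm_L$, with $L\in\mathcal H$ and $W\subset gLg^{-1}$.

**(Ch)** A group $N$ generated by unipotent one-parameter subgroups is the identity component of a real algebraic group [S1, Lemma 2.9]. By Chevalley's theorem, its normalizer in $\mathrm{SL}_q(\mathbb R)$ has a polynomial representation $\rho$ of determinant one whose kernel contains $N$ with finite index.

**Lemma 5.1.** *Let $\phi:{}^*U\to{}^*G$ be ∗-definable, let $w:U\to\mathfrak g$ be continuous and definable, and let $L\in\mathcal H$. Suppose there is no $v\in{}^*(\Gamma p_L)$ with $\phi v$ finite over a real ball. Let $\Sigma_L$ be the Borel set of pairs $(s,g\Gamma)$ for which $g\Gamma p_L$ contains, up to sign, exactly one vector $y$ with $w(s)\wedge y=0$. Then $\mu(\Sigma_L)=0$.*

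*Proof.* Subdivide so that Proposition 3.1 applies to the matrix entries of the linear maps $v\mapsto\phi(s)v$ and $v\mapsto w(s)\wedge\phi(s)v$. If $\mu(\Sigma_L)>0$, there are a real $R$ and a compact $K\subset\Sigma_L$, lying above one piece, such that $\mu(K)>0$ and $|y|<R$ on $K$.

For each real $\delta>0$, the set of $s$ with $(s,\phi(s)\Gamma)$ within $\delta$ of ${}^*K$ has measure greater than $\mu(K)/2$. By overspill this holds for some infinitesimal $\delta$. Call the resulting internal set $E$.

Since $\Gamma p_L$ is closed and discrete, each $s\in E$ has, up to sign, exactly one $v_s\in{}^*(\Gamma p_L)$ such that
$$\phi(s)v_s\text{ is finite},\qquad w(s)\wedge\phi(s)v_s\approx0.\tag{3}$$
Moreover $|\phi(s)v_s|<R$. The vector $v_s$ minimizes $|w(s)\wedge\phi(s)v|$ subject to $|\phi(s)v|\le R$. This minimum is an internal function that is infinitesimal on $E$, so it has an infinitesimal upper bound $\epsilon>0$. Put
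$$F_v=\max\bigl(|\phi v|/R,\ |w\wedge\phi v|/\epsilon\bigr).$$
Then $F_{v_s}(s)\le1$ for $s\in E$.

Fix a real $T>2$ and $s\in E$. By hypothesis, $F_{v_s}$ takes infinite values over every real ball. So there is an infinitesimal ball $B$ centred at $s$ with $\sup_BF_{v_s}=T$.

At any $s'\in E\cap B$, the vector $v_s$ satisfies (3). Thus $v_{s'}=\pm v_s$, and so $F_{v_s}(s')\le1$. By (2), $|E\cap B|\le C'T^{-\alpha}|B|$, with a real $C'$ independent of $s$ and $T$. By (V), $|E|=O(T^{-\alpha})$. For large $T$ this contradicts $|E|>\mu(K)/2$. ∎

**Proposition 5.2.** *Let $\phi:{}^*\Omega\to{}^*G$ be ∗-definable and tight. After subdivision, on each piece $U$ there are $H\in\mathcal H$, $\gamma\in{}^*\Gamma$, a continuous definable $\psi:U\to G$, and ∗-definable maps $\beta:{}^*U\to{}^*G$ and $h:{}^*U\to{}^*H_u$, such that*
$$\phi=\beta h\gamma,\qquad \beta\approx\psi\text{ over }U,\qquad \mu_s=\psi(s)m_H\ \text{ for almost all }s.\tag{4}$$

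*Proof.* We use induction on $\dim G$; the trivial group is clear. Subdivide so that Proposition 3.1 applies to the matrix entries of $\phi$ on $\bigwedge\mathfrak g$, and fix a piece $U$. By tightness, over every real ball there is a point $s$ with $\phi(s)\in G(\mathcal O)\,{}^*\Gamma$.

**Case 1: $\phi\gamma^{-1}p_L$ is finite over a real ball in $U$, for some non-normal $L\in\mathcal H$ and some $\gamma\in{}^*\Gamma$.**

By Proposition 3.1(b) it is finite over $U$. Let $G'$ be the identity component of the stabilizer of $p_L$, and let $\Gamma'=\Gamma\cap G'$. Then $\dim G'<\dim G$. We claim that
$$g\in G(\mathcal O)\,{}^*\Gamma\ \text{ and }\ gp_L\text{ finite}\quad\Longrightarrow\quad g\in G(\mathcal O)\,{}^*\Gamma'.\tag{5}$$
Indeed, write $g=b\delta$ with $b$ finite and $\delta\in{}^*\Gamma$. Then $\delta p_L$ is finite, so it lies in $\Gamma p_L$. As $\Gamma'$ has finite index in the stabilizer of $p_L$ in $\Gamma$, we get $\delta\in\Gamma\cdot{}^*\Gamma'$. This proves (5). In particular, the injection $G'/\Gamma'\to G/\Gamma$ is proper.

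Choose ∗-definably an element $\beta_0(s)$ of least norm in $\phi(s)\gamma^{-1}\,{}^*G'$. By (5), $\beta_0$ is finite at some point over every real ball. By Lemma 2.1, after subdivision $\beta_0\approx\psi_0$ with $\psi_0$ continuous and definable.

The map $\phi'=\beta_0^{-1}\phi\gamma^{-1}$ takes values in ${}^*G'$ and has limit measures $\psi_0(s)^{-1}\mu_s$. By properness it is tight in $G'/\Gamma'$. The induction hypothesis for $\phi'$ gives (4).

**Case 2: Case 1 fails.** It then fails on every open subset of $U$. We prove the following claim by downward induction on $\dim H_u$. Taking $H$ trivial finishes the proof.

*Claim. Suppose $H\in\mathcal H$ is normal in $G$, and $\mu_s$ is $H$-invariant for almost all $s$ in a definable open $U'\subset U$. Then (4) holds, with suitable groups, on a subdivision of $U'$.*

Put $N=H_u$, a normal subgroup of $G$, and take $\rho$ as in (Ch). Then $G/N\to\rho(G)$ is a finite covering of a closed linear group. Apply Lemma 2.2 to $\rho\circ\phi$ for every $i$, and replace $U'$ by a piece.

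Suppose first that Lemma 2.2(a) holds for all $i$. Then $\phi(s)\phi(s_0)^{-1}\in G(\mathcal O)\,{}^*N$ for all $s,s_0$ over $U'$. Choose $s_0$ with $\phi(s_0)\in G(\mathcal O)\gamma$ for some $\gamma\in{}^*\Gamma$. An element $\beta(s)$ of least norm in $\phi(s)\gamma^{-1}\,{}^*N$ is then finite over $U'$. After subdivision, $\beta\approx\psi$. Almost every $\mu_s$ is an $H$-invariant probability measure on $\psi(s)\pi(H)$, so it equals $\psi(s)m_H$. This is (4).

Otherwise Lemma 2.2(b) gives $\eta$ and nonzero nilpotent elements $\bar w(s)\in d\rho(\mathfrak g)$. Lift them definably to nilpotent elements $w(s)\in\mathfrak g$, by taking the nilpotent Jordan part of any definable lift. Subdivide so that $w$ satisfies Lemma 2.1(c).

*Invariance.* By path lifting in $t$, relation (1) holds in $G/N$. Lemma 2.3 with $\Lambda=H\Gamma$, together with tightness, shows that the projection of almost every $\mu_s$ to $G/H\Gamma$ is $e^{\mathbb Rw(s)}$-invariant. Each fibre of this projection carries a unique $H$-invariant probability measure. Hence an $H$-invariant probability measure on $G/\Gamma$ is determined by its projection. So almost every $\mu_s$ is invariant under
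$$W_s=e^{\mathbb Rw(s)}N .$$

*The ergodic components have normal groups.* Consider an ergodic $W_s$-invariant measure $gm_L$ as in (R). Since $N$ is normal, it lies in every conjugate of $L$. Almost every point $g'\Gamma$, with $g'\in gL$, has $W_s$-orbit dense in $g'\pi(L)$, and $w(s)\wedge g'p_L=0$.

Suppose that also $w(s)\wedge g'\delta p_L=0$ with $\delta\in\Gamma$. Then $W_s$ preserves the closed set $g'\delta\pi(L)$, which contains $g'\Gamma$. So $L\subset\delta L\delta^{-1}\Gamma$, and Baire's theorem gives $L=\delta L\delta^{-1}$. Conjugation by $\delta$ preserves the lattice $L\cap\Gamma$, so $\delta p_L=\pm p_L$.

Thus $gm_L$ gives full measure to the fibre of $\Sigma_L$ at $s$. Since Case 1 fails, Lemma 5.1 gives $\mu(\Sigma_L)=0$ for every non-normal $L$. By countability, for almost all $s$, almost all ergodic components of $\mu_s$ have $L$ normal.

*They all have the same group.* By Lemma 2.1(c), for each $L$ the definable set $\{s\in U':w(s)\in\mathfrak l\}$ is either null or all of $U'$. Discard the countably many null sets. Every normal $L$ that still occurs contains the normal subgroup $N'$ generated by all $W_s$, $s\in U'$. Ergodicity then gives $\overline{N'\Gamma}=L\Gamma$. So $L$ is the identity component of $\overline{N'\Gamma}$, independently of $s$ and of the component.

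Almost every $\mu_s$ is therefore invariant under this one normal group $L\in\mathcal H$, and $L_u\supset W_s\supsetneq H_u$. The downward induction applies. ∎

Now return to the setting of Theorem A, and let $\phi$ be the ultraproduct of the $\phi_n$. Apply Proposition 4.1. On the tight pieces, apply Proposition 5.2 to the discrete subgroup $\Gamma$ of $\mathrm{SL}_q(\mathbb R)$. Since $\mu_s$ is carried by the closed subset $G/\Gamma$, we have $\psi(s)H\subset G$ for almost all $s$. So $H\subset G$, and $\beta$ and $\psi$ take values in $G$. Conclusions (i) and (ii) amount to countably many conditions, each valid on a set of indices in the ultrafilter. A diagonal argument gives the subsequence. ∎

## 6. The corollaries

*Proof of Corollary 1.* Conjugating $\Gamma$, assume $x=\pi(e)$. By John's theorem there are affine maps $A_n$ such that $A_n^{-1}B_n$ contains the unit ball and lies in a fixed open ball $\Omega$. Let $A$ and $\phi=\Theta\circ A$ be the ultraproducts, and work in the semialgebraic structure. We use three facts.

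- A polynomial over ${}^*\mathbb R$ of finite degree that is finite, or infinitesimal, over a real ball is so on all of ${}^*\Omega$.
- There is $s_0\in{}^*\Omega$ with $\phi(s_0)=e$.
- A real polynomial $P$ with $P\circ A$ finite on ${}^*\Omega$ is constant, because the inradii tend to infinity.

The first two facts and Proposition 4.1 show that $\phi$ is tight. Take a piece on which (4) holds.

The vector $\phi\gamma^{-1}p_H=\beta p_H$ is finite over the piece, so evaluation at $s_0$ shows that $\gamma^{-1}p_H$ is finite. Hence it lies in $\Gamma p_H$. Replacing $H$ by a $\Gamma$-conjugate, and adjusting $\beta$, $h$ and $\gamma$, we may assume $\gamma p_H=p_H$. Then $\phi p_H$ is finite, so $\Theta p_H\equiv p_H$. Thus $\Theta$, $\gamma$, $\beta$ and $\psi$ normalize $H$ and $H_u$.

Take $\rho$ as in (Ch) for $N=H_u$. The polynomial $\rho(\phi)\rho(\gamma)^{-1}=\rho(\beta)$ is finite over the piece. Evaluation at $s_0$ shows that $\rho(\gamma)^{-1}$ is finite, and hence so is $\rho(\gamma)$. Therefore $\rho(\phi)$ is finite, $\rho\circ\Theta$ is constant, and $\Theta(\mathbb R^d)\subset H_u$.

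Consequently the $H$-invariant measure $\mu_s=\psi(s)m_H$ is carried by $\pi(H)$, so it equals $m_H$. It follows that $\pi(H)=\overline{\Theta(\mathbb R^d)x}$. Thus $H$ depends neither on the piece nor on the ultrafilter. Along the ultrafilter, the sets $A_n^{-1}B_n$ converge in measure to a convex body. So the averages converge to $\int f\,dm_H$ along every nonprincipal ultrafilter, and hence converge. ∎

*Proof of Corollary 2.* Assume the growth condition. Proposition 4.1, with $\mathfrak s_{\mathbb Z}=\mathfrak{sl}_q(\mathbb Z)$, gives tightness. Suppose $H\ne G$ in (4). Then $H_u$ fixes some $v\in D$. This is clear if $H$ is trivial. Otherwise take a multiple of $p_H$, since $\mathfrak h$ is rational [S1, Proposition 3.2] and is not an ideal. Then $\phi\gamma^{-1}v$ is finite over a piece, a contradiction. So almost every $\mu_s$ is Haar measure, for every ultrafilter.

If the condition fails, then for some ultrafilter and some $v\in{}^*D$, $\phi v$ is finite over a real ball. Over a smaller ball, $\phi v\approx\bar v$ with $\bar v$ continuous. There $\mu_s$ is carried by $\{g\Gamma:\bar v(s)\in gD\}$, which is Haar-null. ∎

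## 7. Nilmanifolds

From now on the o-minimal structure is arbitrary, $G$ is unipotent, and $\Gamma$ is a lattice. Since $X$ is compact, ${}^*G=G(\mathcal O)\,{}^*\Gamma$.

**Lemma 7.1.** *Let $w:U\to\mathfrak g$ satisfy Lemma 2.1(c); we allow $U$ to be a point. Let $H$ be the smallest normal rational subgroup with $w(U)\subset\mathfrak h$. Then for almost all $(s,g)\in U\times G$, the flow $e^{tw(s)}$ on $g\pi(H)$ is minimal and uniquely ergodic.*

*Proof.* By Green's theorem [AGH], it suffices that $\chi(\mathrm{Ad}(g^{-1})w(s))\ne0$ for each of the countably many nonzero rational Lie algebra homomorphisms $\chi:\mathfrak h\to\mathbb R$.

Suppose one of these definable functions vanishes on a set of positive measure. Then it vanishes on an open set. It is polynomial in $g$ and linear in $w(s)$, so it vanishes identically. Thus $w(U)$ lies in the ideal $\bigcap_{g\in G}\mathrm{Ad}(g)\ker\chi$. Since $\Gamma$ is Zariski dense, this intersection may be taken over $g\in\Gamma$, so the ideal is rational. This contradicts the minimality of $H$. ∎

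*Proof of Theorem A for unipotent $G$.* We prove (4) by induction on $\dim G$. If Lemma 2.2(a) holds for all $i$, then (4) holds with the trivial group. Otherwise almost every $\mu_s$ is invariant under $e^{\mathbb Rw(s)}$, with $w\neq0$. Subdivide, take $H$ from Lemma 7.1, and apply the induction hypothesis in $G/H$. On each piece this gives a rational subgroup $M/H$.

If $M\ne G$, then $\phi\in G(\mathcal O)\,{}^*M\gamma$ over the piece, for some $\gamma\in{}^*\Gamma$. Split off a factor of least norm, as in Case 1 above, and apply the induction hypothesis in $M$.

If $M=G$, then $\mu_s$ projects to Haar measure on $G/H\Gamma$. By Lemma 7.1 its conditional measures on the fibres are Haar measures. So (4) holds with the group $G$. ∎

### Limit sets

The induction needs auxiliary parameters and $\mathcal O$-definable sets. For $\mathcal X\subset\mathcal O^k\times{}^*G$, let $Y(\mathcal X)\subset\mathbb R^k\times X$ be the closure of
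$$\{(\operatorname{st}c,\operatorname{st}\pi(g)):(c,g)\in\mathcal X\}.$$
A definable set $Z\subset\mathbb R^k\times G$, a rational subgroup $L$ and an element $\gamma\in{}^*\Gamma$ determine a *block*
$$\{(c,bl\gamma):(c,b)\in\operatorname{st}^{-1}Z,\ l\in{}^*L\}.$$
Its *shadow* is its image under $(c,g)\mapsto(\operatorname{st}c,\operatorname{st}\pi(g))$, namely $\{(c,\pi(zl)):(c,z)\in Z,\ l\in L\}$.

**Proposition 7.2.** *Every $\mathcal O$-definable set $\mathcal X\subset\mathcal O^k\times{}^*G$ is contained in a finite union of blocks whose shadows lie in $Y(\mathcal X)$.*

*Proof.* We use induction on $\dim G$, for all $k$ at once. The case of the trivial group is (O1). Put $Y=Y(\mathcal X)$. Call a subset of $\mathcal X$ *good* if it is contained in finitely many blocks with shadows in $Y$.

**Step 1.** *For a proper rational subgroup $M$ and $\gamma\in{}^*\Gamma$, the set $\mathcal X\cap(\mathcal O^k\times G(\mathcal O)\,{}^*M\gamma)$ is good.*

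Apply the induction hypothesis in $M$, with $(c,b)$ as the parameter, to
$$\mathcal X'=\{((c,b),m):b\in G(\mathcal O),\ m\in{}^*M,\ (c,bm\gamma)\in\mathcal X\}.$$
The map $((c,b),m)\mapsto(c,bm\gamma)$ sends a block with data $(Z,L,\delta)$ into the block with data $(Z',L,\delta\gamma)$, where $Z'=\{(c,bz):((c,b),z)\in Z\}$. The continuous map $((c,b),y)\mapsto(c,by)$ sends the first shadow onto the second, and sends $Y(\mathcal X')$ into $Y$. This proves Step 1.

Call a unit vector $w\in{}^*\mathfrak g$ a *direction* at $(c,g)\in\mathcal X$ if for every $t\in\mathcal O$ there is $(c',g')\in\mathcal X$ with $c'\approx c$ and $g'g^{-1}\approx e^{tw}$. The set $\mathcal D$ of such triples $(c,w,g)$ is $\mathcal O$-definable. Since $Y$ is closed,
$$(c,w,y)\in Y(\mathcal D)\quad\Longrightarrow\quad\{c\}\times\overline{e^{\mathbb Rw}y}\subset Y.\tag{6}$$

**Step 2.** *The set $\mathcal X_0$ of points of $\mathcal X$ having no direction is good.*

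By Step 1 with $M$ trivial, it suffices to show that the projection of $\mathcal X_0$ to ${}^*G$ meets only finitely many cosets $G(\mathcal O)g$. Suppose it meets infinitely many.

Take a series $G=G_0\supset\dots\supset G_m=\{e\}$ of connected normal subgroups with one-dimensional quotients. Put $Q_j=G(\mathcal O)\,{}^*G_j$. For some $j$, the projection meets infinitely many cosets of $Q_{j+1}$ inside a single coset $Q_jg_0$. Fix $\zeta\in\mathfrak g_j\setminus\mathfrak g_{j+1}$. These cosets have the form $Q_{j+1}e^{t\zeta}g_0$, and $t,t'$ give the same coset exactly when $t-t'\in\mathcal O$.

By (O2) and (O3) there is a ∗-definable curve $(c(t),\phi(t))$ in $\mathcal X_0$, defined on an interval of infinite length, with $\phi(t)\in Q_{j+1}e^{t\zeta}g_0$. Reparametrize it affinely by ${}^*(0,1)$. Then $\phi(s)\phi(s')^{-1}$ is infinite for distinct real $s,s'$. So Lemma 2.2(a) cannot hold on any piece. Now (1), together with Lemma 2.1(a) applied to $c$, gives a direction at a point of $\mathcal X_0$. This is a contradiction.

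**Step 3.** For a definable set $C$ of pairs $(c,w)$ with $|w|=1$, let $\mathcal D_C$ be the part of $\mathcal D$ where $\operatorname{st}(c,w)\in C$. Let $\mathcal X_C$ be its projection to $\mathcal X$. *Every $\mathcal X_C$ is good.* Together with Step 2, this proves the proposition.

We use a second induction, on $\dim C$. By cell decomposition and Lemma 2.1(c), we may identify $C$ with an open set, or a point, on which the coordinate $w$ satisfies the hypothesis of Lemma 7.1. Let $H\ne\{e\}$ be the group given there.

Apply the proposition to the image of $\mathcal D_C$ in $G/H$, with $(c,w)$ as the parameter. The points of $\mathcal X_C$ that come from blocks whose subgroup is proper in $G/H$ form a good set, by Step 1.

The remaining points lie in $\mathcal X_{C'}$, where $C'\subset C$ is the definable set of parameters occurring in the shadows of blocks with subgroup $G/H$. Let $C''$ be the interior of $C'$ in $C$. Since $\dim(C'\setminus C'')<\dim C$, it remains to treat $\mathcal X_{C''}$.

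Let $(c,w)\in C''$ and $g\in G$. By the choice of $C'$ and compactness of $X$, the fibre of $Y(\mathcal D)$ at $(c,w)$ maps onto $G/H\Gamma$. So it contains a point $y\in g\pi(H)$. For a dense set of $((c,w),g)\in C''\times G$, Lemma 7.1 gives $\overline{e^{\mathbb Rw}y}=g\pi(H)$, and then (6) gives $(c,\pi(g))\in Y$.

As $Y$ is closed, $P\times X\subset Y$, where $P$ is the projection of $C''$ to $\mathbb R^k$. The block with data $(P\times\{e\},G,e)$ contains $\mathcal X_{C''}$ and has shadow $P\times X$. ∎

*Proof of Theorem B.* Suppose $\pi(F_n)\to Y$, and let $\mathcal X$ be the ultraproduct of the $F_n$. Then $Y=\operatorname{st}\pi(\mathcal X)$. Proposition 7.2 with $k=0$ gives blocks $\mathcal B_i$, with data $(Z_i,L_i,\gamma_i)$, such that $Y=\bigcup\pi(Z_iL_i)$.

To bound dimensions, choose ∗-definably an element $\beta_i(g)$ of least norm in $g\gamma_i^{-1}\,{}^*L_i$. It is finite for $g\in\mathcal B_i$. By (O1), the set $Z_i'=\operatorname{st}\beta_i(\mathcal X\cap\mathcal B_i)$ is definable. It has dimension at most $d$, because it lies in $\operatorname{st}\beta_i(\mathcal X)$. Moreover
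$$\operatorname{st}\pi(\mathcal X\cap\mathcal B_i)\subset\pi(Z_i'L_i)\subset\pi(Z_iL_i),$$
so we may replace $Z_i$ by $Z_i'$.

Conversely, let $Y$ have the stated form. We may assume each $Z_i$ is a cell. Choose $w_i\in\mathfrak l_i$ generating a minimal flow on $\pi(L_i)$. If $Z_i=\{z\}$, put $F_{i,n}=\{ze^{tw_i}:0\le t\le n\}$. Otherwise choose a coordinate $f_i$ that is an open map on $Z_i$, and put
$$F_{i,n}=\{ze^{nf_i(z)w_i}:z\in Z_i\}.$$
The sets $F_n=\bigcup_iF_{i,n}$ are uniformly definable, have dimension at most $d$, and satisfy $\pi(F_n)\subset Y$. Long orbit segments of a minimal flow on a compact space become uniformly dense. So every point of $Y$ is a limit of points of $\pi(F_n)$, and $\pi(F_n)\to Y$. ∎

*Proof of Theorem C.* Let $G=\mathbb R^m$, and let $\mathcal K$ be the field of germs at $+\infty$ of definable functions. By (O4), for each positive infinite $\tau$, the map $a\mapsto a(\tau)$ embeds $\mathcal K$, with its ring of bounded germs, elementarily in $({}^*\mathbb R,\mathcal O)$. So a formula over $\mathcal K$ defines a set $\mathcal X(\tau)$ for each $\tau$, and standard parts of such sets do not depend on $\tau$.

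Now allow blocks with data $(Z,L,a)$, where $L$ is any subspace and $a\in\mathcal K^m$, with $a(\tau)$ in place of $\gamma$. Let $\pi$ be any continuous homomorphism from $G$ to a compact torus $\mathbb T$ with dense image. The shadow of such a block is
$$\{(c,\ \pi(z)+y+\operatorname{st}\pi(a(\tau))):(c,z)\in Z,\ y\in\overline{\pi(L)}\}.$$
Proposition 7.2 holds for $\mathcal X(\tau)$ with one finite list of blocks valid for all $\tau$ and all $\pi$. The proof is the same induction, with three changes.

1. In Step 1, $M$ is any proper subspace, mapped to the torus $\overline{\pi(M)}$. The map on shadows includes translation by $\operatorname{st}\pi(a(\tau))$.
2. In Step 2, the finitely many cosets have representatives in $\mathcal K^m$, by elementarity.
3. In Step 3, $H$ is the linear span of the vectors $w$ occurring in $C$, and $G/H$ is mapped to $\mathbb T/\overline{\pi(H)}$. In place of Lemma 7.1, Kronecker's theorem and Lemma 2.1(c) give $\overline{\pi(\mathbb Rw)}=\overline{\pi(H)}$ for almost all $(c,w)\in C$.

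With these changes, no choice in the construction involves $\tau$ or $\pi$.

Apply this to $\mathcal X(\tau)=F_\tau$. For every $\Gamma$, the Hausdorff limits at $\infty$ are exactly the sets
$$\operatorname{st}\pi(F_\tau)=\bigcup_{i=1}^r\bigl(\pi(Z_i+L_i^\Gamma)+\operatorname{st}\pi(a_i(\tau))\bigr),$$
as $\tau$ ranges over the positive infinite numbers. The tuples $(\operatorname{st}\pi(a_i(\tau)))_i$ are the limit points of the definable curve $(a_1(t),\dots,a_r(t))$ modulo $\Gamma^r$. By [PS2, Theorem 4.14 and the proof of Theorem 7.5], they form the image of $u+V^{\Gamma^r}$, where the affine subspace $u+V$ does not depend on $\Gamma$. Replacing each $Z_i$ by $Z_i+u_i$ completes the proof. ∎
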